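\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\cK}{{\cal K}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\NA}{\overline{\rm NA}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\subs}[1]{\par\medskip\noindent{\it #1}\par\nopagebreak\smallskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1} }
\newenvironment{stat}[1]{\par\medskip\noindent{\bf #1.} \begingroup\sl}{\endgroup\par\medskip}

\title{Symplectic bounds for the spectrum of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Polterovich proved that the first eigenvalue is bounded on the set of
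K\"ahler metrics compatible with a given rational symplectic form, and
left the irrational case open, even for the 4-torus. We prove that the
bound exists on {\it every} closed symplectic manifold, and that it holds
for all eigenvalues with the growth prescribed by Weyl's law. The proof
has two independent parts. First, we estimate the eigenvalues of an
arbitrary closed K\"ahler manifold by its volume, its mean scalar
curvature and the nef threshold of its canonical class. No line bundles
or meromorphic functions are available here, and the test functions come
from an auxiliary twisted K\"ahler-Einstein metric. Second, we show that
the nef threshold is a symplectic invariant.

\sect{1. Introduction and main results}

\subs{1.1 Motivation and an overview}

Let $(M,\Omega)$ be a closed connected symplectic manifold of dimension
$2n$. A Riemannian metric $g$ is {\it compatible} if
$g=\Omega(\cdot,J\cdot)$ for an almost complex structure $J$. It is
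K\"ahler when $J$ is integrable. Let
$0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the
Laplacian of $g$ on functions. Our subject is the following problem,
raised in [P, Remark 1.2.C] and again in [Bu].

\head{Question.} Is $\lambda_1(M,g)$ bounded from above as $g$ runs over
all compatible K\"ahler metrics?

\medskip
Here is what is known about this question and its neighbours.

\medskip\noindent
{\it 1.1.A Surfaces.} For $n=1$ the answer is positive by the theorems of
Hersch [He] and Yang-Yau [Y-Y]. Korevaar [Kor] treated the higher
eigenvalues, and Hassannezhad [Ha] refined his estimate to
$\lambda_k\cdot{\rm Area}\le C(k+{\rm genus})$.

\medskip\noindent
{\it 1.1.B All compatible metrics.} If $n\ge2$ and $J$ is not required to
be integrable, then $\lambda_1$ is unbounded. This was shown by
Polterovich [P] for products with $T^4$, by Mangoubi [Ma] for products
with $T^2$, and by Buhovsky [Bu] in general.

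\medskip\noindent
{\it 1.1.C K\"ahler metrics with a fixed complex structure.} Fix $J$ and
a K\"ahler class. On projective manifolds Bourguignon, Li and Yau [B-L-Y]
bounded $\lambda_1$, and Kokarev [Kok] proved that $\lambda_k\le Ck$. He
asked whether the eigenvalues are bounded on every K\"ahler manifold, and
whether there are bounds compatible with Weyl's law. Recently Yuan [Yu]
obtained $\lambda_k\le Ck$ on every closed K\"ahler manifold, and
$\lambda_k\le Ck^{1/n}$ on projective ones. His constants depend on $J$.

\medskip\noindent
{\it 1.1.D K\"ahler metrics with a fixed symplectic form.} Polterovich
[P, Theorem 1.2.B] answered the Question when $[\Omega]$ is rational. His
proof uses a projective embedding of controlled degree, and the bound
grows with the denominator of $[\Omega]$.

\subs{1.2 Eigenvalues of compatible K\"ahler metrics}

Our main result requires no assumption on $(M,\Omega)$.

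\begin{stat}{Theorem 1.2.A}
For every closed connected symplectic manifold $(M,\Omega)$ of dimension
$2n$ there is a constant $B(M,\Omega)$ such that
$$\lambda_k(M,g)\le C_n\Big(\frac{k}{\Vol(M)}\Big)^{1/n}+B(M,\Omega)$$
for all compatible K\"ahler metrics $g$ and all $k\ge1$. The constant
$C_n$ depends only on $n$.
\end{stat}

By Weyl's law the exponent $1/n$ cannot be lowered, and by 1.1.B the
integrability cannot be dropped. The theorem is the conjunction of
1.3.A and 1.4.A below, which also give a formula for $B(M,\Omega)$.

\subs{1.3 The nef threshold}

Write $w=[\Omega]$ and $c_1=c_1(TM)\in H^2(M,\R)$. We identify classes of
top degree with their integrals, and set
$$\bar c=\frac{c_1w^{n-1}}{w^n}.$$
The mean scalar curvature of a compatible K\"ahler metric is
$4\pi n\bar c$. For an integrable compatible $J$ the {\it nef threshold}
is
$$\tau(J)=\inf\{t>0\;|\;tw-c_1\ \hbox{is a K\"ahler class on }(M,J)\}.$$
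Thus $\tau(J)\ge\bar c$, and $\tau(J)=0$ exactly when the canonical class
$-c_1$ is nef, that is, lies in the closure of the K\"ahler cone.

\begin{stat}{Theorem 1.3.A}
Let $(M,\Omega,J,g)$ be a closed connected K\"ahler manifold of complex
dimension $n$. Then for all $k\ge1$
$$\lambda_k(M,g)\le
C_n\Big(\Big(\frac{k}{\Vol(M)}\Big)^{1/n}+\tau(J)-\bar c\Big).$$
\end{stat}

For fixed $J$ the right hand side depends only on the K\"ahler class. So
Kokarev's second question has a positive answer on all closed K\"ahler
manifolds. For minimal manifolds we get a direct generalization of the
inequality in 1.1.A.

\begin{stat}{Corollary 1.3.B}
If the canonical class is nef, then
$\lambda_k\le C_n\big((k/\Vol(M))^{1/n}+|\bar c|\big)$. In particular
$$\lambda_k(M,g)\,\Vol(M)^{1/n}\le C_nk^{1/n}$$
for every K\"ahler metric on a complex torus, on a K3 surface, or on any
other closed connected manifold with $c_1=0$.
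\end{stat}

\head{Remark 1.3.C.} None of the three terms in 1.3.A can be deleted. The
first is forced by Weyl's law. For the others take closed hyperbolic
surfaces $\Sigma_j$ whose genus tends to infinity while $\lambda_1$ stays
away from zero [B-B-D]. They have $\tau=0$, so the term $-\bar c$ is
needed. Their products with the unit sphere have $\bar c=0$, unbounded
volume and $\lambda_1$ away from zero, so $\tau$ is needed too. We do not
know the best value of $C_n$, nor whether $\tau$ can be omitted for all
manifolds which are not uniruled.

\subs{1.4 The threshold is a symplectic invariant}

Suppose that $(M,\Omega)$ has a compatible K\"ahler metric. We attach to
$(M,\Omega)$ two numbers. Choose bases in the real cohomology groups and
put
$$P(t)=\prod_{j=1}^n\det\big((tw-c_1)^j:H^{n-j}(M,\R)\to
H^{n+j}(M,\R)\big).$$
The hard Lefschetz theorem for $w$ shows that this polynomial is not
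zero. Let $t_0$ be its largest positive root, with $t_0=0$ if there is
none.

Next, for $A\in H_2(M,\Z)$ with $c_1(A)=1$ consider the genus zero
Gromov-Witten invariant with two marked points
$$\GW(A)=\int_{[\overline{\cal M}_{0,2}(A,J)]^{\rm vir}}
(\ev_1^*w+\ev_2^*w)^n .$$
It does not depend on the compatible almost complex structure $J$, and it
vanishes if the space $\overline{\cal M}_{0,2}(A,J)$ of stable maps is
empty [F-O], [L-T], [Si]. Set
$$\hbar=\inf\{w(A)\;|\;c_1(A)=1,\ \GW(A)\ne0\}\in(0,\infty].$$
This number is positive because for a fixed $J$ the areas of non-constant
$J$-holomorphic spheres are bounded away from zero [McD-S].

\begin{stat}{Theorem 1.4.A}
Every integrable compatible $J$ satisfies $\tau(J)=\max(t_0,1/\hbar)$.
\end{stat}

\head{Proof of 1.2.A:} Apply 1.3.A and 1.4.A, and take
$B(M,\Omega)=C_n(\max(t_0,1/\hbar)-\bar c)$.
\QED

\head{Remark 1.4.B.} If $w$ is integral, then $w^n\ge1$ and
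$\tau\le n+1$ (see 5.2). For $k=1$ Theorem 1.3.A then gives back the
inequality $\lambda_1\le{\rm const}(n)\,(n+2-\bar c)$ of [P].

\subs{1.5 On the proofs}

To prove 1.3.A we construct a second K\"ahler metric $\eta$ on $(M,J)$.
Its class is controlled, its Ricci curvature is at least $-1$, and each of
its balls of radius $1/50$ carries at most the fraction $1/(2k)$ of the
volume of $g$. A partition of unity by such balls gives the estimate.

Several ingredients are borrowed. The fixed point argument which selects
$\eta$ plays the role of the balancing in [He] and [B-L-Y]. The
computation in 3.1 is that of Schumacher [Sch] and P\u aun [Pa], and 3.2
is a variant of Demailly's concentration of mass [De]. Convexity is played
against a pole at one point in the spirit of Berndtsson-Lempert [B-L] and
Fujita [Fu]. The last step of 2.3 is an averaging argument of the kind
used by Kr\"oger [Kr].

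The alternative behind 1.4.A is due to Wi\'sniewski [W1], [W2]: on a
projective manifold, an extremal ray is either detected by the hard
Lefschetz theorem or has a family of rational curves of the expected
dimension. Its relation to Gromov-Witten invariants is discussed in [W2]
and [T], and related arguments for K\"ahler families appear in [L-L-R] and
[C-R-W]. We carry it out for an arbitrary K\"ahler class, relying on the
recent K\"ahler cone theorem [H-P], [Ou]. Neither that theorem nor
Gromov-Witten theory is used for 1.3.A and 1.3.B.

Section 2 reduces 1.3.A to two propositions, which are proved in sections
3 and 4. Section 5 contains the proof of 1.4.A.

\sect{2. An auxiliary metric}

In sections 2--4 the K\"ahler manifold $(M,\Omega,J,g)$ is fixed, and
$\mu=\Omega^n/w^n$ is its normalized volume. Volume forms are smooth and
positive.

\subs{2.1 The twisted K\"ahler-Einstein equation}

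For a K\"ahler form $\eta=i\sum\eta_{j\bar k}dz_j\wedge d\bar z_k$ and a
real function $F$ put $|\partial F|^2_\eta=\eta^{j\bar k}F_jF_{\bar k}$.
The Riemannian gradient satisfies
$|\nabla F|_\eta^2=2|\partial F|_\eta^2$. The Ricci form of a volume form
$\nu$ is $\Ric(\nu)=-\ddb\log\nu$. It represents $2\pi c_1$, and
$\Ric(\eta)=\Ric(\eta^n)$.

We use two classical results [Au], [Ya]. Let $\beta$ be a K\"ahler form
and $\nu$ a volume form.

\smallskip
(AY) There is a unique smooth $u$ with $\beta+\ddb u>0$ and
$(\beta+\ddb u)^n=e^u\nu$.

(Y) If $\int\nu=\int\beta^n$, then $\nu$ is the $n$-th power of a unique
K\"ahler form in $[\beta]$.

\smallskip\noindent
By the implicit function theorem both solutions depend smoothly on
parameters.

Fix numbers $a>\tau(J)$ and $t>0$. Choose a K\"ahler form $\theta$ in the
class $2\pi(aw-c_1)$. By the $\partial\bar\partial$-lemma there is a
volume form $\nu$ with $\Ric(\nu)=2\pi a\Omega-\theta$. Let $\cK$ be the
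set of all K\"ahler forms in the class $tw$, and let $V=t^nw^n$. To every
$T\in\cK$ the statement (AY) assigns a K\"ahler form
\begin{equation}\label{ke}
\eta=\eta_T=\theta+T+\ddb u,\qquad \eta^n=e^u\nu .
\end{equation}
Taking Ricci forms we find
\begin{equation}\label{ric}
\Ric(\eta)=2\pi a\Omega+T-\eta\ \ge\ T-\eta\ \ge\ -\eta .
\end{equation}
The metrics $\eta$ and $g$ will be compared only through the relations
\begin{equation}\label{comp}
|\partial F|_\Omega^2\le|\partial F|_\eta^2\;\tr_\Omega\eta,\qquad
\int_M\tr_\Omega\eta\;d\mu=n\big(t+2\pi(a-\bar c)\big).
\end{equation}
The first is the trace of
$i\partial F\wedge\bar\partial F\le|\partial F|^2_\eta\,\eta$, and the
second is cohomological.

Let $LF=\tr_\eta(\ddb F)$ and
$$R=R_T=(1-L)^{-1}=\int_0^\infty e^{-s}e^{sL}\,ds.$$
The operator $R$ preserves positivity, fixes constants and is symmetric
with respect to $\eta^n$. Recall the Bochner inequality
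\begin{equation}\label{boch}
L|\partial F|_\eta^2\ \ge\ |\partial\bar\partial F|_\eta^2
+2\,{\rm Re}\,W(LF)+\Ric_{j\bar k}W^j\overline{W^k},
\end{equation}
where $W$ is the vector field $W^j=\eta^{j\bar k}F_{\bar k}$.

\begin{stat}{Lemma 2.1.A}
If $h:M\to[0,1]$ is smooth, then $|\nabla Rh|_\eta\le5$.
\end{stat}

\head{Proof:} Let $F=e^{sL}h$, so that $0\le F\le1$. By (\ref{ric}) and
(\ref{boch}),
$$(\partial_s-L)\big(s|\partial F|^2_\eta+F^2\big)\le
(s-1)|\partial F|^2_\eta .$$
The maximum principle gives $|\partial F|^2_\eta\le1/s$ for $s\le1$, and
the semigroup property gives $|\partial F|^2_\eta\le1$ for $s\ge1$.
Integrating against $e^{-s}ds$ we get $|\partial Rh|_\eta\le3$. Finally
$3\sqrt2<5$.
\QED

\subs{2.2 Two propositions}

The first proposition says that the kernel of $R$ at any point has a
definite part of its mass on a region of universally bounded $T$-volume.

\begin{stat}{Proposition 2.2.A}
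For every $T\in\cK$ and $x\in M$ there is a smooth function
$h:M\to[0,1]$ such that
$$\int_Mh\,T^n\le(4\pi n)^n\qquad\hbox{and}\qquad(R_Th)(x)\ge\frac15 .$$
\end{stat}

Define a probability measure $\mu_T$ by
$\int h\,d\mu_T=\int R_Th\,d\mu$. The second proposition says that $T$ can
be chosen so that its normalized volume form is almost $\mu_T$. We write
$\|\cdot\|$ for the total variation norm, that is, the $L^1$-norm of the
density.

\begin{stat}{Proposition 2.2.B}
For every $\delta>0$ there is $T\in\cK$ with
$\|\mu_T-V^{-1}T^n\|<\delta$.
\end{stat}

\subs{2.3 Proof of Theorem 1.3.A}

1) Choose $t=4\pi n(40k/w^n)^{1/n}$, so that $V=40(4\pi n)^nk$. Take $T$
from 2.2.B with $\delta=1/(40k)$. Distances and balls below refer to
$\eta=\eta_T$. Given $x\in M$, let $h$ be the function from 2.2.A. We have
$Rh\ge0$ everywhere, and $Rh\ge1/10$ on $B(x,1/50)$ by 2.1.A. Hence
$$\frac1{10}\,\mu\big(B(x,1/50)\big)\le\int h\,d\mu_T\le
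\frac{(4\pi n)^n}{V}+\delta=\frac1{20k}.$$
Thus every ball of radius $1/50$ has $\mu$-measure at most $1/(2k)$.

\medskip
2) Put $\rho=1/100$, and let $\{x_i\}$ be a maximal set of points at
mutual distances at least $\rho$. The balls $B(x_i,\rho)$ cover $M$, and
the balls $B(x_i,\rho/2)$ are disjoint. By (\ref{ric}) and the
Bishop-Gromov inequality, no point lies in more than $N_n$ of the balls
$B_i=B(x_i,2\rho)$, where $N_n$ depends only on $n$. Set
$$\chi_i=\max\big(0,\,2-{\rm dist}(\cdot,x_i)/\rho\big),\qquad
f_i=\chi_i\Big(\sum_j\chi_j^2\Big)^{-1/2}.$$
Then $\sum f_i^2=1$, and $f_i$ vanishes outside $B_i$. We have
$\sum\chi_j^2\ge1$, and the radial projection to the unit sphere does not
expand outside the unit ball. So
$\sum|\nabla f_i|^2_\eta\le N_n\rho^{-2}$ almost everywhere, and
(\ref{comp}) yields
\begin{equation}\label{energy}
\sum_i\int|\nabla f_i|^2_g\,d\mu\le
10^4\,nN_n\big(t+2\pi(a-\bar c)\big).
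\end{equation}

\medskip
3) Let $e_0,e_1,\dots$ be an orthonormal basis of $L^2(\mu)$ consisting of
eigenfunctions of $g$, and put $b_j=\sum_i(\int f_ie_j\,d\mu)^2$. By
Parseval's identity $\sum b_j=1$, and $\sum\lambda_jb_j$ is the left hand
side of (\ref{energy}). By the Cauchy-Schwarz inequality and step 1,
$$b_j\le\sum_i\mu(B_i)\int f_i^2e_j^2\,d\mu\le\frac1{2k}.$$
Therefore $\sum_{j\ge k}b_j\ge1/2$, and $\lambda_k$ is at most twice the
right hand side of (\ref{energy}). Now let $a$ decrease to $\tau(J)$, and
recall that $w^n=n!\,\Vol(M)$.
\QED

\sect{3. Concentration at a point}

Here we prove 2.2.A. The function $h$ will be a multiple of the initial
velocity of a path of potentials which ends at a potential with a deep
well at $x$. We fix $T$ and $x$, write $\eta=\eta_T$, and put
$T_\phi=T+\ddb\phi$.

\subs{3.1 Convexity}

Let $\phi_s$, $s\in[0,1]$, be a smooth path with $\phi_0=0$ and
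$T_s:=T_{\phi_s}>0$. Let $\eta_s$ and $u_s$ be the solution of (\ref{ke})
for $T_s$, and set $\psi_s=\phi_s+u_s-u_0$. Then $\psi_0=0$ and
\begin{equation}\label{path}
\eta_s=\eta+\ddb\psi_s,\qquad\eta_s^n=e^{\psi_s-\phi_s}\eta^n .
\end{equation}
Dots denote derivatives in $s$.

\begin{stat}{Lemma 3.1.A}
If $\ddot\phi\ge|\partial\dot\phi|^2_{T_s}$ for all $s$, then
$R_T\dot\phi_0\le\psi_1$ on $M$.
\end{stat}

\head{Proof:} In this proof $L$ and the unmarked norms refer to $\eta_s$.
Differentiating the logarithm of the second equation in (\ref{path}) twice
we get
$$(1-L)\dot\psi=\dot\phi,\qquad
(1-L)\ddot\psi=\ddot\phi-|\partial\bar\partial\dot\psi|^2 .$$
Apply (\ref{boch}) to $F=\dot\psi$, and use
$L\dot\psi=\dot\psi-\dot\phi$ and $\Ric(\eta_s)\ge T_s-\eta_s$. This gives
\begin{align*}
(L-1)|\partial\dot\psi|^2&\ge|\partial\bar\partial\dot\psi|^2
-2\,{\rm Re}\,W\dot\phi+(T_s)_{j\bar k}W^j\overline{W^k}\\
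&\ge|\partial\bar\partial\dot\psi|^2-|\partial\dot\phi|^2_{T_s}.
\end{align*}
Adding the equation for $\ddot\psi$ we obtain
$$(1-L)\big(\ddot\psi-|\partial\dot\psi|^2\big)\ge
\ddot\phi-|\partial\dot\phi|^2_{T_s}\ge0 .$$
By the maximum principle $\ddot\psi\ge|\partial\dot\psi|^2\ge0$. Hence
$R_T\dot\phi_0=\dot\psi_0\le\psi_1$.
\QED

\subs{3.2 A potential with a well}

Choose holomorphic coordinates $z$ centered at $x$ and defined for
$|z|<1$. Let $0<r<1/4$ and $\Lambda=\log r^{-2}$. In the rest of section 3
the letter $C$ denotes constants which may depend on all the data except
$r$.

\begin{stat}{Lemma 3.2.A}
There is a smooth function $v$ with $T_v>0$ such that

{\rm(i)} $-3n\Lambda-C\le v\le0$;

{\rm(ii)} $e^v\le Cr^{4n}$ on $\{|z|\le r\}$;

{\rm(iii)} $\int|v|\,T_v^n\le2n(4\pi n)^n\Lambda+C$.
\end{stat}

\head{Proof:} Fix a smooth $\zeta:M\to[0,1]$ which is supported in
$\{|z|\le1/2\}$ and equals 1 on $\{|z|\le1/4\}$. Put
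$$\ell=2n\zeta\log(|z|^2+r^2),\qquad\sigma=\ddb\log(|z|^2+r^2).$$
Then $-2n\Lambda\le\ell\le0$ and $|\ell|\le4n\zeta\,\big|\log|z|\big|$.
Moreover $\int_{\C^n}\sigma^n=(2\pi)^n$, and
$0\le\sigma\le C(|z|^2+r^2)^{-1}T$ on the support of $\zeta$. The terms of
$\ddb\ell$ which contain derivatives of $\zeta$ are bounded uniformly in
$r$. So $T_\ell\le DT+2n\zeta\sigma$ for a constant $D>0$ independent of
$r$. The volume form $\Xi=(DT+2n\zeta\sigma)^n$ satisfies
$$\Xi\le Ce^{n\Lambda}T^n,\qquad
\Xi\le(2n\zeta\sigma)^n+C(1+\zeta|z|^{2-2n})T^n .$$
Since $|z|^{2-2n}\log|z|$ is locally integrable, the second inequality
implies
\begin{equation}\label{xi}
\int\Xi\le C,\qquad\int|\ell|\,\Xi\le2n(4\pi n)^n\Lambda+C .
\end{equation}

Using (AY), solve $T_v^n=e^{v-\ell}\,\Xi$. At a maximum point of $v-\ell$
we have $0<T_v\le T_\ell$, hence $T_v^n\le\Xi$. Thus $v\le\ell$
everywhere, which gives (ii) and the upper bound in (i). At a minimum
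point of $v$ we have $T^n\le T_v^n\le Ce^{v-\ell+n\Lambda}T^n$, which
gives the lower bound. Finally,
$$|v|\,T_v^n=\big((\ell-v)+|\ell|\big)e^{v-\ell}\,\Xi\le(1+|\ell|)\,\Xi,$$
so (iii) follows from (\ref{xi}).
\QED

\subs{3.3 Proof of Proposition 2.2.A}

Let $v$ be as in 3.2.A. By a theorem of Chen [Ch] (see also [Bl]), for
every small $\varepsilon>0$ there is a smooth path $\phi_s$, $s\in[0,1]$,
with $\phi_0=0$, $\phi_1=v$, $T_s>0$ and
\begin{equation}\label{geod}
\big(\ddot\phi-|\partial\dot\phi|^2_{T_s}\big)\,T_s^n=\varepsilon\,T^n .
\end{equation}
Take such a path with $\varepsilon\le1$. It is convex in $s$, so
$\dot\phi_0\le v\le\dot\phi_1$. We establish three estimates for
$\dot\phi_0$.

\medskip
1) Let $m=\min v$. Suppose that the function $\phi_s-sm-s(s-1)$ on
$[0,1]\times M$ has a minimum with $0<s<1$. Regard $s$ as $y+\bar y$ for a
complex variable $y$. The complex Hessian at the minimum is non-negative,
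so
$$\begin{pmatrix}\ddot\phi&\dot\phi_{\bar k}\\
\dot\phi_j&(T_s)_{j\bar k}\end{pmatrix}\ge
\begin{pmatrix}2&0\\0&T_{j\bar k}\end{pmatrix}.$$
Taking determinants we contradict (\ref{geod}). The minimum is therefore
attained on the boundary, where the function is non-negative. It follows
that $\dot\phi_0\ge m-1$, and by 3.2.A(i)
$$0\le-\dot\phi_0\le3n\Lambda+C .$$

\medskip
2) Integration by parts gives
$$\frac d{ds}\int\dot\phi\;T_s^n=
\int\big(\ddot\phi-|\partial\dot\phi|^2_{T_s}\big)T_s^n=\varepsilon V.$$
Since $\dot\phi_1\ge v$, we conclude from 3.2.A(iii) that
$$\int(-\dot\phi_0)\,T^n\le\int|v|\,T_v^n+V\le2n(4\pi n)^n\Lambda+C .$$

\medskip
3) Let $\varphi$ be a local potential of $\eta$ in our chart. Then
$\psi_1+\varphi$ is plurisubharmonic, and so is its exponential. The mean
value inequality, 3.2.A(ii) and (\ref{path}) give
$$e^{\psi_1(x)}\le Cr^{-2n}\int_{|z|\le r}e^{\psi_1}\eta^n
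\le Cr^{2n}\int_Me^{\psi_1-v}\eta^n=Cr^{2n}\int_M\eta_1^n .$$
The last integral is cohomological. Thus $\psi_1(x)\le-n\Lambda+C$, and by
3.1.A
$$R_T(-\dot\phi_0)(x)\ge n\Lambda-C .$$

\medskip
By these three estimates, $h=-\dot\phi_0/(4n\Lambda)$ has all the required
properties once $r$ is small enough.
\QED

\sect{4. Balancing the volume}

Here we prove 2.2.B. In this section $C$ denotes constants which may
depend on all the data except $T\in\cK$.

\subs{4.1 A compactness property}

The forms $T$ and $\eta_T$ can degenerate, but the measures $\mu_T$
cannot.

\begin{stat}{Lemma 4.1.A}
The set $\{\mu_T\;|\;T\in\cK\}$ is totally bounded in the norm
$\|\cdot\|$. It consists of volume forms.
\end{stat}

\head{Proof:} 1) By the symmetry of $R$,
$$\mu_T=f\eta^n=fe^u\nu,\qquad\hbox{where}\quad f=R(\mu/\eta^n).$$
At a minimum point of $u$ equation (\ref{ke}) gives $e^u\nu\ge\theta^n$.
Hence $u\ge-C$ and $\mu\le C\eta^n$. It follows that the smooth function
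$f$ satisfies $0<f\le C$.

\medskip
2) We have $Lu=n-\tr_\eta(\theta+T)\le n$. Therefore $u\le(1-L)(u+n)$, and
so $Ru\le u+n$. By Jensen's inequality
$$\int u\,d\mu_T\le n+\int u\,d\mu\le n+\log\int e^u\,d\mu\le C,$$
since $\int e^u\nu=\int\eta^n$ does not depend on $T$. Together with
$u\ge-C$ this shows that $\mu_T\{u>K\}\le C/K$ for all $K\ge1$. Setting
$u_K=\min(u,K)$ we get
$$\|\mu_T-fe^{u_K}\nu\|\le C/K .$$
By Rellich's theorem it remains to show that, for each fixed $K$, the
functions $fe^{u_K}$ are bounded in the Sobolev space $W^{1,1}(M,g)$. The
functions $f$ and $u_K$ are uniformly bounded, so it suffices to bound
their gradients in $L^1(\mu)$.

\medskip
3) Since $\ddb u=\eta-\theta-T$, integration by parts yields
$$\int|\partial u_K|^2_\Omega\,d\mu=-\int u_K\,\tr_\Omega(\ddb u)\,d\mu
\le\sup|u_K|\int\tr_\Omega(\eta+\theta+T)\,d\mu\le CK .$$
Next, multiply the equation $(1-L)f=\mu/\eta^n$ by $f\eta^n$ and
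integrate. We get $\int|\partial f|^2_\eta\,\eta^n\le\int f\,d\mu\le C$.
By (\ref{comp}) and $\mu\le C\eta^n$,
$$\int|\partial f|_\Omega\,d\mu\le
\Big(\int|\partial f|^2_\eta\,d\mu\Big)^{1/2}
\Big(\int\tr_\Omega\eta\,d\mu\Big)^{1/2}\le C .$$
This proves the lemma.
\QED

\subs{4.2 Proof of Proposition 2.2.B}

By 4.1.A there are volume forms $\mu_1,\dots,\mu_N$ of total mass 1 such
that every $\mu_T$ lies at distance less than $\delta$ from one of them.
For a point $p=(p_1,\dots,p_N)$ of the standard simplex, (Y) provides a
form $T(p)\in\cK$ with $T(p)^n=V\sum p_i\mu_i$. The functions
$$q_i(p)=\max\big(0,\ \delta-\|\mu_{T(p)}-\mu_i\|\big)$$
are continuous and have positive sum. By Brouwer's theorem the map
$p\mapsto q(p)/\sum q_i(p)$ has a fixed point $p$. For this point,
$\|\mu_{T(p)}-\mu_i\|<\delta$ whenever $p_i>0$. Hence
$\|\mu_{T(p)}-\sum p_i\mu_i\|<\delta$. This proves 2.2.B, and with it
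Theorem 1.3.A.
\QED

\sect{5. Rational curves and the nef threshold}

It remains to prove 1.4.A. Fix an integrable compatible $J$, and write
$\tau=\tau(J)$ and $\xi=\tau w-c_1$. The class $\xi$ is nef.

One inequality is immediate. For $t>\tau$ the class $tw-c_1$ is K\"ahler,
so $P(t)\ne0$ by the hard Lefschetz theorem. Thus $t_0\le\tau$. If
$c_1(A)=1$ and $\GW(A)\ne0$, then $A$ is represented by a holomorphic
stable map, so $\tau w(A)-1=\xi(A)\ge0$. Thus $1/\hbar\le\tau$.

For the opposite inequality we may assume that $\tau>0$. Then $\xi$ is not
a K\"ahler class, because the K\"ahler cone is open.

\subs{5.1 The cone theorem}

Let $\NA$ be the closed cone spanned by the classes of closed positive
currents of bidimension $(1,1)$. It is dual to the nef cone. We use the
following result.

\smallskip
{\sl For every K\"ahler class $\gamma$ on a compact K\"ahler manifold
there are finitely many rational curves $\Gamma_i$ such that}
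$$\NA=\{z\in\NA\;|\;(\gamma-c_1)(z)\ge0\}+\sum_i\R_{\ge0}[\Gamma_i].$$
This is a special case of Theorem 0.5 of Hacon and P\u aun [H-P], which
builds on work of Cao and H\"oring [C-H]. That theorem assumes that a
compact K\"ahler manifold is uniruled exactly when its canonical class is
not pseudoeffective, and this was proved by Ou [Ou, Theorem 1.1]. See
[H-L-X] for the unconditional statement.

Take $\gamma=\tau w/2$. As $\xi$ lies on the boundary of the nef cone, it
vanishes on a non-zero element of $\NA$, and hence on each of the summands
of this element. But $\xi=(\gamma-c_1)+\gamma$ is positive on the non-zero
elements of the first cone. So $\xi$ vanishes on one of the rational
curves $\Gamma_i$.

\subs{5.2 Spheres of least area}

Consider the non-constant holomorphic spheres on which $\xi$ vanishes. On
each of them $c_1=\tau w$ takes a positive integer value. Let $A$ be the
class of such a sphere for which this value is minimal. Since $\xi$ is
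nef, it vanishes on every component of a genus zero stable map in the
class $A$. By minimality, such a map has just one non-constant component,
and this component is not multiply covered.

Let $H$ be the complex space of holomorphic maps $\CP^1\to M$ in the class
$A$. By deformation theory its dimension at each point is at least
$n+c_1(A)$. The group $G=PSL(2,\C)$ acts on $H$ freely and properly, and
$S=H/G$ is compact by Gromov's compactness theorem. Let
$U=H\times_G\CP^1$ be the universal $\CP^1$-bundle over $S$. Then
$$Y=U\times_SU=\overline{\cal M}_{0,2}(A,J)$$
is a compact complex space. Its irreducible components $Y_i$ have
dimensions
\begin{equation}\label{dim}
d_i\ge n+c_1(A)-1\ge n .
\end{equation}
The next statement is Mori's breaking lemma. We include a proof which does
not use projectivity.

\begin{stat}{Lemma 5.2.A}
The fiber of $(\ev_1,\ev_2):Y\to M\times M$ over a point $(p,q)$ with
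$p\ne q$ is finite.
\end{stat}

\head{Proof:} The fiber is the quotient of
$\{f\in H\;|\;f(0)=p,\ f(\infty)=q\}$ by $\C^*$. Let $Z$ be an irreducible
component of the fiber and $\tilde Z$ its preimage. Fix coordinates near
$p$ and $q$. The Taylor coefficients of order $j\ge1$ of $f$ at $0$ and at
$\infty$ are holomorphic functions on $\tilde Z$, of weights $j$ and $-j$
respectively. Choose a coefficient $b$ at $\infty$, of some order $l\ge1$,
which does not vanish identically. For every coefficient $c$ of order $j$
at $0$, the function $c^lb^j$ descends to the compact space $Z$ and is
therefore constant. So on the set $\{b=1\}\subset\tilde Z$ all the
coefficients at $0$ are locally constant. They determine $f$, hence this
set is discrete. It projects onto a non-empty open subset of $Z$, so $Z$
is a point.
\QED

The spheres are non-constant, so $\ev_1\ne\ev_2$ at a general point of
each $Y_i$. By the lemma $(\ev_1,\ev_2)$ is generically finite on $Y_i$,
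and consequently
\begin{equation}\label{pos}
\int_{Y_i}(\ev_1^*w+\ev_2^*w)^{d_i}>0 .
\end{equation}
We also see that $d_i\le2n$. So $c_1(A)\le n+1$ by (\ref{dim}), and
$\tau\le(n+1)/w(A)$, as was used in 1.4.B.

\subs{5.3 Proof of Theorem 1.4.A}

1) Suppose first that $d_i>n$ for some $i$. We claim that $P(\tau)=0$, so
that $\tau\le t_0$. Define a bilinear form on $H^*(M,\R)$ by
$$Q(\alpha,\beta)=\int_{Y_i}\ev_1^*\alpha\cup\ev_2^*\beta .$$
It is non-zero by (\ref{pos}). The pull-back of $\xi$ to $U$ vanishes on
the fibers of $U\to S$, so by the Leray-Hirsch theorem it comes from $S$.
Hence $\ev_1^*\xi=\ev_2^*\xi$, and
$Q(\xi\alpha,\beta)=Q(\alpha,\xi\beta)$.

Assume that $P(\tau)\ne0$. Then the Lefschetz decomposition holds for
$\xi$: the cohomology is spanned by classes $\xi^j\alpha$, where $\alpha$
has degree $p\le n$ and $\xi^{n-p+1}\alpha=0$. Take two such classes
$\xi^j\alpha$ and $\xi^l\beta$, where $\alpha$ and $\beta$ have degrees
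$p$ and $q$. The value of $Q$ on them can be non-zero only if
$p+q+2(j+l)=2d_i\ge2n+2$. In that case $j+l\ge n+1-\max(p,q)$, so
$\xi^{j+l}$ annihilates $\alpha$ or $\beta$. As
$$Q(\xi^j\alpha,\xi^l\beta)=Q(\xi^{j+l}\alpha,\beta)
=Q(\alpha,\xi^{j+l}\beta),$$
we obtain $Q=0$, a contradiction.

\medskip
2) Suppose now that $d_i=n$ for all $i$. By (\ref{dim}) we have
$c_1(A)=1$, and $Y$ has the expected dimension. The virtual class lies in
$H_{2n}(Y,{\bf Q})$, so it has the form $\sum m_i[Y_i]$. We recall why
$m_i>0$.

The virtual class is the Euler class of the Cauchy-Riemann section,
localized at its zero set [Si]. Hence $m_i$ can be computed near a general
point of $Y_i$. Such a point is a map with smooth domain and no
automorphisms. Since $J$ is integrable, the Cauchy-Riemann section is
holomorphic near this point. Its finite-dimensional reduction is a
holomorphic map from an open subset of $\C^{n+e}$ to $\C^e$, for some
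$e\ge0$, whose zero set is an open piece of $Y_i$. The orientations are
the complex ones, and $m_i$ is the local degree of this map on an
$e$-dimensional complex disc transverse to $Y_i$. The local degree of a
holomorphic map at an isolated zero is positive (for $e=0$ it is 1).

Now (\ref{pos}) shows that $\GW(A)>0$. Therefore $w(A)\ge\hbar$ and
$\tau=1/w(A)\le1/\hbar$.

\medskip
In both cases $\tau\le\max(t_0,1/\hbar)$, as required.
\QED

\begin{thebibliography}{McD-S}

\bibitem[Au]{Au} T. Aubin, \'Equations du type Monge-Amp\`ere sur les
vari\'et\'es k\"ahl\'eriennes compactes, Bull. Sci. Math. 102 (1978).

\bibitem[B-L]{BL} B. Berndtsson, L. Lempert, A proof of the
Ohsawa-Takegoshi theorem with sharp estimates, J. Math. Soc. Japan 68
(2016).

\bibitem[Bl]{Bl} Z. B\l ocki, On geodesics in the space of K\"ahler
metrics, in: Advances in Geometric Analysis, International Press, 2012.

\bibitem[B-L-Y]{BLY} J.-P. Bourguignon, P. Li, S.-T. Yau, Upper bound for
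the first eigenvalue of algebraic submanifolds, Comment. Math. Helv. 69
(1994).

\bibitem[Bu]{Bu} L. Buhovsky, Unboundedness of the first eigenvalue of the
Laplacian in the symplectic category, arXiv:1207.3829.

\bibitem[B-B-D]{BBD} P. Buser, M. Burger, J. Dodziuk, Riemann surfaces of
large genus and large $\lambda_1$, Lecture Notes in Math. 1339, Springer,
1988.

\bibitem[C-H]{CH} J. Cao, A. H\"oring, Rational curves on compact K\"ahler
manifolds, arXiv:1502.03936.

\bibitem[C-R-W]{CRW} J. Chen, S. Rao, K. Wang, Matsumura's extension
problem for pluricanonical forms in K\"ahler families I, arXiv:2609.40040.

\bibitem[Ch]{Ch} X. X. Chen, The space of K\"ahler metrics, J. Diff. Geom.
56 (2000).

\bibitem[De]{De} J.-P. Demailly, A numerical criterion for very ample line
bundles, J. Diff. Geom. 37 (1993).

\bibitem[Fu]{Fu} K. Fujita, Optimal bounds for the volumes of
K\"ahler-Einstein Fano manifolds, Amer. J. Math. 140 (2018).

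\bibitem[F-O]{FO} K. Fukaya, K. Ono, Arnold conjecture and Gromov-Witten
invariant, Topology 38 (1999).

\bibitem[H-L-X]{HLX} C. Hacon, Y. Li, L. Xie, Fujiki class $\cal C$
varieties and a K\"ahler criterion, arXiv:2608.20588.

\bibitem[H-P]{HP} C. Hacon, M. P\u aun, On the canonical bundle formula
and adjunction for generalized K\"ahler pairs, arXiv:2404.12007.

\bibitem[Ha]{Ha} A. Hassannezhad, Conformal upper bounds for the
eigenvalues of the Laplacian and Steklov problem, J. Funct. Anal. 261
(2011).

\bibitem[He]{He} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes, C. R. Acad. Sci. Paris 270 (1970).

\bibitem[Kok]{Kok} G. Kokarev, Bounds for Laplace eigenvalues of K\"ahler
metrics, Adv. Math. 365 (2020).

\bibitem[Kor]{Kor} N. Korevaar, Upper bounds for eigenvalues of conformal
metrics, J. Diff. Geom. 37 (1993).

\bibitem[Kr]{Kr} P. Kr\"oger, Upper bounds for the Neumann eigenvalues on
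a bounded domain in Euclidean space, J. Funct. Anal. 106 (1992).

\bibitem[L-T]{LT} J. Li, G. Tian, Virtual moduli cycles and Gromov-Witten
invariants of general symplectic manifolds, arXiv:alg-geom/9608032.

\bibitem[L-L-R]{LLR} M.-L. Li, X.-L. Liu, S. Rao, Deformation invariance
of canonical nefness in smooth K\"ahler morphisms, arXiv:2609.14435.

\bibitem[Ma]{Ma} D. Mangoubi, Spectral flexibility of symplectic manifolds
$T^2\times M$, arXiv:math/0508128.

\bibitem[McD-S]{MS} D. McDuff, D. Salamon, $J$-holomorphic Curves and
Symplectic Topology, 2nd ed., AMS, 2012.

\bibitem[Ou]{Ou} W. Ou, A characterization of uniruled compact K\"ahler
manifolds, arXiv:2501.18088.

\bibitem[Pa]{Pa} M. P\u aun, Relative adjoint transcendental classes and
Albanese map of compact K\"ahler manifolds with nef Ricci curvature, Adv.
Stud. Pure Math. 74 (2017).

\bibitem[P]{P} L. Polterovich, Symplectic aspects of the first eigenvalue,
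J. reine angew. Math. 502 (1998); arXiv:dg-ga/9705003.

\bibitem[Sch]{Sch} G. Schumacher, Positivity of relative canonical bundles
and applications, Invent. Math. 190 (2012).

\bibitem[Si]{Si} B. Siebert, Symplectic Gromov-Witten invariants, in: New
Trends in Algebraic Geometry, Cambridge Univ. Press, 1999.

\bibitem[T]{T} Z. Tian, Symplectic geometry and rationally connected
4-folds, arXiv:1208.4343.

\bibitem[W1]{W1} J. Wi\'sniewski, On deformation of nef values, Duke Math.
J. 64 (1991).

\bibitem[W2]{W2} J. Wi\'sniewski, Cohomological invariants of complex
manifolds coming from extremal rays, arXiv:math/9803010.

\bibitem[Y-Y]{YY} P. Yang, S.-T. Yau, Eigenvalues of the Laplacian of
compact Riemann surfaces and minimal submanifolds, Ann. Scuola Norm. Sup.
Pisa 7 (1980).

\bibitem[Ya]{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge-Amp\`ere equation I, Comm. Pure Appl. Math.
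31 (1978).

\bibitem[Yu]{Yu} Y. Yuan, Upper bounds of the Laplace spectrum on compact
K\"ahler manifolds, arXiv:2609.15593.

\end{thebibliography}

\end{document}
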